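\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfP}{\mathsf P}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\corr}{corr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{Thm}{Theorem}
\newtheorem{Assumption}{Assumption}
\newtheorem{Lem}{Lemma}
\theoremstyle{definition}
\newtheorem{Exa}{Example}

\begin{document}

\title[Dependence in the Critical Ising Model]{Maximal Correlation and Mutual Information in the Critical Ising Model above Four Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The critical Ising model is long range dependent, and limit theorems for its spin field do not control the dependence between arbitrary events in two regions. We show that in dimension $d\geq5$ the mutual information and the squared maximal correlation between a ball of radius $r$ and the exterior of a ball of radius $R\geq 2r$ are of order $(r/R)^{d-2}$, uniformly in the scale. For two macroscopic regions, we prove that both measures of dependence converge to their values for the continuum Gaussian free field. Hence the theorem of Kolmogorov and Rozanov holds asymptotically: the maximal correlation is attained by linear statistics. For concentric balls the limits are explicit.
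\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Critical Ising Model}

Let $\mu$ be the Gibbs measure of the nearest-neighbour Ising model $(\sigma_x)_{x\in\Z^d}$ at the critical inverse temperature $\beta_c$ and zero external field. In dimension $d\geq5$ this measure is unique (Aizenman and Fern\'andez \cite{AF}). Its covariance function $G(x,y):=\mu(\sigma_x\sigma_y)$ is of order $|x-y|^{2-d}$, by the infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS} and the lower bound of Duminil-Copin and Panis \cite{DP}. The covariances are therefore not summable, and linear statistics need the normalization
\[
\phi_L(f):=L^{-(d+2)/2}\sum_{x\in\Z^d}f(x/L)\,\sigma_x .
\]
Aizenman \cite{Aiz} and Fr\"ohlich \cite{Fro} proved that these statistics are asymptotically Gaussian. The natural limit is the Gaussian free field $\phi$, the centered Gaussian field on $\R^d$ with covariance proportional to $|x-y|^{2-d}$.

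\subsection{Measures of Dependence}

For $A\subset\Z^d$ write $\sigma_A=(\sigma_x)_{x\in A}$. The maximal correlation of two sets is
\[
\rho(A,B):=\sup\corr\big(f(\sigma_A),g(\sigma_B)\big),
\]
where the supremum is taken over all square integrable functions. Their mutual information $I(A,B)$ is the relative entropy of the law of $(\sigma_A,\sigma_B)$ with respect to the product of its marginals. We refer to Bradley \cite{Bra} for background. For Gaussian fields both quantities are determined by linear statistics, see Kolmogorov and Rozanov \cite{KR} and Gelfand and Yaglom \cite{GY}.

At a critical point, one expects the dependence between two separated regions to be governed by their shapes and not by their common scale. More strongly, the mutual information should have a finite limit which is determined by the continuum field; see Casini and Huerta \cite{CH} for this principle in quantum field theory. Convergence of $\phi_L$ yields only lower bounds, because information may be stored at the lattice scale. For instance, if $\sigma'$ is an independent copy of $\sigma$, the field $\sigma_x+\frac12(-1)^{x_1+\dots+x_d}\sigma'_x$ has the same scaling limits as $\sigma$, but twice the mutual information.

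Let $\Lambda_r(x):=\{z\in\Z^d:|z-x|\leq r\}$ and $\Lambda_r:=\Lambda_r(0)$. In the plane, the crossing estimates of Duminil-Copin, Hongler and Nolin \cite{DHN} show that the boundary condition outside $\Lambda_R$ is forgotten in $\Lambda_r$ as soon as $R/r$ is large. In dimension three, Li, Mei and Xia \cite{LMX} recently proved that a plus boundary condition at a comparable distance increases probabilities by at most a constant factor. In high dimensions no estimate of this uniform type can hold:

\begin{Exa}[Plus Boundary Condition]\label{exa:plus}
Let $d\geq5$ and $R\geq2r$. Van Engelenburg, Garban, Panis and Severo \cite{EGPS} proved that a plus boundary condition outside $\Lambda_R$ gives the spins in $\Lambda_r$ a mean of order $1/R$. The total spin of $\Lambda_r$ then has a mean of order $r^d/R$, while its standard deviation is $O(r^{(d+2)/2})$ both with and without the boundary condition. If $R/r$ is fixed and $r\to\infty$, the two laws on $\Lambda_r$ become mutually singular.
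\end{Exa}

So one has to average over boundary conditions, as $\rho$ and $I$ do. The estimates available for $d\geq5$ require $R$ to grow faster than $r$. A monotone coupling and \cite{EGPS} bound the total variation distance by $Cr^{d-1}/R$. Peyre's tensorization method \cite{Pey}, combined with the inequality of Ding, Song and Sun \cite{DSS}, bounds $\rho(\Lambda_r,\Lambda_R^c)^2$ by $Cr^{d-1}R^{3-d}$, which is of order $r^2$ if $R/r$ is fixed. The mixing theorem of Aizenman and Duminil-Copin \cite{ADC} for random currents needs $R\geq r^\alpha$ with some $\alpha>1$; see also Panis \cite{Pan}. To our knowledge, it was open whether $I(\Lambda_r,\Lambda_{2r}^c)$ is bounded in $r$ in any dimension $d\geq5$.

In this paper we determine the order of both quantities and their scaling limits for all $d\geq5$. The results are stated in Section \ref{sec:main}. Section \ref{sec:appl} contains consequences for events and for the FK-Ising model, and the proofs are given in Section \ref{sec:proof} and Appendix \ref{app}.

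\section{Main Results}\label{sec:main}

\subsection{Statement of the Theorems}

We begin with the condition on the model:
\begin{Assumption}\label{ass:model}
$d\geq5$, and $\mu$ is the critical nearest-neighbour Ising measure on $\Z^d$.
\end{Assumption}
Our proofs use mean-field bounds, and we make no claim for $d=3$ or $d=4$.

Next, we describe the regions. For $U\subset\R^d$ put $U_L:=\{x\in\Z^d:x/L\in U\}$, and let $U^\delta$ be the open $\delta$-neighbourhood of $U$.
\begin{Assumption}\label{ass:sets}
$U,V\subset\R^d$ are nonempty bounded open sets with disjoint closures.
\end{Assumption}
Let $\rho_\phi(U,V)$ and $I_\phi(U,V)$ be the maximal correlation and the mutual information between $(\phi(f))_{f\in C_c^\infty(U)}$ and $(\phi(g))_{g\in C_c^\infty(V)}$. They do not change if $\phi$ is multiplied by a constant. Finally, we exclude sets whose boundaries carry additional information:
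\begin{Assumption}\label{ass:reg}
$I_\phi(U^\delta,V^\delta)\to I_\phi(U,V)$ as $\delta\downarrow0$.
\end{Assumption}
This concerns the Gaussian field only, and we verify it for all Lipschitz domains in the next subsection. Our results are as follows.

\begin{Thm}\label{thm:order}
Under Assumption \ref{ass:model} there are constants $c,C>0$, depending only on $d$, such that for all $1\leq r\leq R/2$
\[
c\Big(\frac rR\Big)^{d-2}\leq\rho(\Lambda_r,\Lambda_R^c)^2\leq C\Big(\frac rR\Big)^{d-2},\qquad
c\Big(\frac rR\Big)^{d-2}\leq I(\Lambda_r,\Lambda_R^c)\leq C\Big(\frac rR\Big)^{d-2}.
\]
\end{Thm}

\begin{Thm}\label{thm:limit}
Under Assumptions \ref{ass:model}, \ref{ass:sets} and \ref{ass:reg} we have $I_\phi(U,V)<\infty$ and, as $L\to\infty$,
\[
I(U_L,V_L)\longrightarrow I_\phi(U,V),\qquad \rho(U_L,V_L)\longrightarrow\rho_\phi(U,V).
\]
Moreover, $\rho_\phi(U,V)$ is the supremum of $\lim_L\corr(\phi_L(f),\phi_L(g))$ over nonzero $f\in C_c^\infty(U)$ and $g\in C_c^\infty(V)$.
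\end{Thm}

Thus no statistic of the two regions, however irregular, is asymptotically more correlated than the best linear ones.

We reveal the spins one at a time, as in \cite{Pey}, but in a random order which starts with a sparse set around each region. A revealed set of density $q$ screens correlations beyond distance $q^{-1/2}$. This gives Theorem \ref{thm:order} and reduces Theorem \ref{thm:limit} to sets of density of order $L^{-2}$. We then show that prediction from such sets is asymptotically linear. Gradual revealing is a localization scheme in the sense of Chen and Eldan \cite{CE}. The idea of combining such a scheme with the inequality of \cite{DSS} and the mean-field bound on the susceptibility is due to Bauerschmidt and Dagallier \cite{BD}, who used it for log-Sobolev inequalities.

\subsection{Examples for our Assumptions}

\begin{Exa}[Concentric Balls]
Let $0<r<R$, $U=\{|x|<r\}$ and $V=\{R<|x|<2R\}$. The coefficients of $\phi$ with respect to spherical harmonics are independent Gaussian Markov processes in the radius. In degree $k$ their covariance at radii $s\leq t$ is proportional to $s^kt^{2-d-k}$. The canonical correlations of $U$ and $V$ are therefore $(r/R)^{k+(d-2)/2}$, with multiplicity $N_k=\binom{k+d-1}{d-1}-\binom{k+d-3}{d-1}$. They depend continuously on $r/R$, and Assumption \ref{ass:reg} follows. By the Markov property of $\mu$, we may replace $V_L$ by $\Lambda_{RL}^c$. Theorem \ref{thm:limit} gives
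\[
\rho(U_L,\Lambda_{RL}^c)\to\Big(\frac rR\Big)^{\frac{d-2}2},\qquad
I(U_L,\Lambda_{RL}^c)\to-\frac12\sum_{k\geq0}N_k\log\Big(1-\Big(\frac rR\Big)^{2k+d-2}\Big).
\]
\end{Exa}

\begin{Exa}[Lipschitz Domains]
Let $U,V$ satisfy Assumption \ref{ass:sets} and have Lipschitz boundaries. Let $P_U$ be the orthogonal projection onto the closed span of $\phi(f)$, $f\in C_c^\infty(U)$. Then $I_\phi(U,V)=-\frac12\log\det(1-P_UP_VP_U)$ by \cite{GY}. On distributions supported in a fixed ball, the standard deviation of $\phi(f)$ is equivalent to the $H^{-1}$ norm. Moreover, $C_c^\infty(U)$ is dense among the elements of $H^{-1}$ supported in $\overline U$ (McLean \cite[Theorem 3.29]{McL}). Hence $P_{U^\delta}\downarrow P_U$ strongly, and likewise for $V$. For small $\delta_0$, the quantity $I_\phi(U^{\delta_0},V^{\delta_0})$ is finite by \eqref{eq:lower} and \eqref{eq:finite} below, which do not use Assumption \ref{ass:reg}. So $P_{U^{\delta_0}}P_{V^{\delta_0}}$ is a Hilbert--Schmidt operator of norm less than one. Its compressions $P_{U^\delta}P_{V^\delta}$ converge to $P_UP_V$ in Hilbert--Schmidt norm, and Assumption \ref{ass:reg} holds.
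\end{Exa}

\section{Applications}\label{sec:appl}

\subsection{Decoupling of Events}

If an event $E$ depends on $\Lambda_r$ and an event $F$ depends on $\Lambda_R^c$, Theorem \ref{thm:order} gives
\[
|\mu(E\cap F)-\mu(E)\mu(F)|\leq C(r/R)^{(d-2)/2}\sqrt{\mu(E)\mu(F)}.
\]
No monotonicity of the events is required. By Pinsker's inequality, the expected total variation distance between the law of $\sigma_{\Lambda_r}$ given $\sigma_{\Lambda_R^c}$ and its unconditional law is at most $C(r/R)^{(d-2)/2}$. So the planar mixing property does hold for typical boundary conditions, in contrast to Example \ref{exa:plus}.

\subsection{The FK-Ising Model}

In the coupling of Edwards and Sokal \cite{ES}, the edges are independent given the spins, and the law of an edge depends only on the spins at its endpoints. Such local randomization increases neither $\rho$ nor $I$. The upper bounds of Theorem \ref{thm:order} and the decoupling inequality above therefore hold for the critical FK-Ising measure as well, with the edges inside $\Lambda_r$ and inside $\Lambda_R^c$ in place of the spins.

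\section{Proofs}\label{sec:proof}

\subsection{Auxiliary Results}

Assumption \ref{ass:model} is in force throughout. Constants $c,C>0$ depend only on $d$, unless we say otherwise. We write $\langle x\rangle=1+|x|$ and $M_Q=\sum_{x\in Q}\sigma_x$. For a function $\Psi$ of the spins, $\partial_x\Psi$ is half the difference between its values at $\sigma_x=1$ and at $\sigma_x=-1$. For couplings $J\geq0$, let $G_J$ be the zero-field two-point function. Let $G^P$ be the critical two-point function after removal of all edges that meet $P$.

A \emph{$p$-percolation} is a random set $\Pi$, independent of $\sigma$, which contains each site $x$ independently with probability $p(x)$. Here $p$ has finite support. Conditioning on $\sigma_\Pi$ includes conditioning on $\Pi$, and $\E$ is the expectation over all randomness.

We use the FKG and Griffiths inequalities, and the fact that the conditional variance of a spin given any other spins is at least $c$. We also use the following results. Statements for finite graphs are applied in a large box with free boundary condition and pass to the limit.

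\begin{enumerate}
\item[(A)] (Ding, Song and Sun \cite[Theorem 1.1]{DSS}.) In an Ising model with couplings $J\geq0$ and an arbitrary real external field,
\[
0\leq\tfrac12\big(\E[\sigma_y\mid\sigma_x=1]-\E[\sigma_y\mid\sigma_x=-1]\big)\leq G_J(x,y).
\]
In particular $0\leq\Cov(\sigma_x,\sigma_y)\leq G_J(x,y)$.
\item[(B)] We have $c\langle x-y\rangle^{2-d}\leq G(x,y)\leq C\langle x-y\rangle^{2-d}$ by \cite{FSS,DP}. Together with \cite[Proposition 5.9]{ADC}, this gives $|G(x,y)-G(x',y)|\leq C\langle x-y\rangle^{1-d}$ for neighbours $x,x'$.
\item[(C)] For every $\beta\in[0,\beta_c)$ there is a set $S$ with $0\in S\subset\Lambda_{C/\sqrt{\beta_c-\beta}}$ and
\[
\beta\sum_{u\in S,\ v\notin S,\ u\sim v}G_{S,\beta}(0,u)\leq\tfrac12,
\]
where $G_{S,\beta}$ is the two-point function of the model on $S$. Indeed, let $L(\beta)$ be the smallest radius of such a set. By \cite[Theorems 1.3 and 1.4]{DP}, $G_\beta(0,x)\geq c\langle x\rangle^{2-d}$ up to distances of order $L(\beta)$. By \cite{Aiz}, $\sum_xG_\beta(0,x)\leq C/(\beta_c-\beta)$. Hence $L(\beta)^2\leq C/(\beta_c-\beta)$.
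\item[(D)] (\cite{Aiz,Fro}.) For $f\in C_c^\infty(\R^d)$ we have $\mu(e^{\phi_L(f)})-e^{\Var(\phi_L(f))/2}\to0$.
\end{enumerate}

\begin{Lem}\label{lem:mart}
Let $\nu$ be a zero-field Ising measure with couplings in $[0,\beta_c]$, conditioned on the spins in a finite set $P$. Let $\Psi$ be a local function with $|\partial_y\Psi|\leq b(y)$. For distinct sites $z_1,\dots,z_n$ put
\[
g_k=\sum_yb(y)G^{P\cup\{z_1,\dots,z_{k-1}\}}(z_k,y),\qquad \Delta=\nu(\Psi\mid\sigma_{z_1},\dots,\sigma_{z_n})-\nu(\Psi).
\]
Then $|\Cov_\nu(\Psi,\sigma_{z_1})|\leq g_1$, $\nu(\Delta^2)\leq\sum_kg_k^2$ and $\nu(e^{\lambda\Delta})\leq\exp(\frac{\lambda^2}2\sum_kg_k^2)$.
\end{Lem}

\begin{proof}
Conditioning on spins removes the incident edges and creates an external field. The functions $\sum_yb(y)\sigma_y\pm\Psi$ are increasing. So by FKG, (A) and Griffiths' inequality, the two possible values of the $k$-th martingale increment of $\Delta$ differ by at most $2g_k$. The claims follow from this and Hoeffding's lemma.
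\end{proof}

We next consider two lists $X=(x_1,\dots,x_n)$ and $Y=(y_1,\dots,y_m)$, all sites being distinct. Put $P_{ij}=\{x_1,\dots,x_{i-1},y_1,\dots,y_{j-1}\}$ and
\[
g_{ij}=G^{P_{ij}}(x_i,y_j),\qquad \cE_j=\sum_ig_{ij}^2,\qquad \cE=\sum_j\cE_j .
\]
The chain rule gives
\begin{equation}\label{eq:chain}
I(X,Y)=\sum_{i,j}I(\sigma_{x_i};\sigma_{y_j}\mid\sigma_{P_{ij}}).
\end{equation}
If two spins have means $m,m'$, variances $v,v'\geq c$ and covariance $\Gamma$, their density with respect to the product law is $1+\Gamma(\sigma-m)(\sigma'-m')/(vv')$. Their mutual information is thus
\begin{equation}\label{eq:binary}
\frac{\Gamma^2}{2vv'}\big(1+O(|\Gamma|)\big).
\end{equation}

Part (a) of the next lemma is a tensorization bound of the kind studied in \cite{Pey}. Part (b) uses a moving exponent, as in Neveu's proof of hypercontractivity \cite{Nev}.

\begin{Lem}\label{lem:lists}
\textup{(a)} Each term in \eqref{eq:chain} is at most $Cg_{ij}^2$, and $\rho(X,Y)^2\leq C\cE$.

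\textup{(b)} Suppose that $\max_j\cE_j\leq c$, and put $\kappa=e^{-C\cE}$. For every function $f$ of $\sigma_X$ with $\mu(f^2)\leq1$ and every $N\geq1$,
\[
\big\|\mu\big(|f|1_{\{|f|>N\}}\mid\sigma_Y\big)\big\|_2\leq2\kappa^{-1}N^{-\kappa}.
\]
\end{Lem}

\begin{proof}
The first claim follows from \eqref{eq:binary} and (A). Let $\nu_j$ be $\mu$ conditioned on the spins at $y_1,\dots,y_{j-1}$. Let $m_j$ and $v_j\geq c$ be the mean and variance of $\sigma_{y_j}$ under $\nu_j$, and put $\Delta_j=\nu_j(\sigma_{y_j}\mid\sigma_X)-m_j$. By Lemma \ref{lem:mart}, $\nu_j(\Delta_j^2)\leq\cE_j$ and $\nu_j(e^{\lambda\Delta_j})\leq e^{\lambda^2\cE_j/2}$. For a function $f$ of $\sigma_X$, orthogonality of martingale increments yields
\[
\Var\big(\mu(f\mid\sigma_Y)\big)=\sum_j\mu\Big(\frac{\Cov_{\nu_j}(f,\Delta_j)^2}{v_j}\Big)\leq C\cE\Var(f).
\]
This proves (a).

For (b), let $E$ be an event depending on $\sigma_X$, and put $\pi_j=\nu_j(E)$ and $\delta_j=\nu_j(\Delta_j\mid E)$. By Bayes' formula, $\pi_{j+1}=\pi_j(1+Z)$ with $Z=\delta_j(\sigma_{y_j}-m_j)/v_j$. Jensen's inequality gives $e^{\lambda\delta_j}\leq e^{\lambda^2\cE_j/2}/\pi_j$ for all $\lambda$, so that $\delta_j^2\leq2\cE_j\log(1/\pi_j)$. For $0\leq a\leq1$ we have $(1+Z)^{1+a}\leq1+(1+a)Z+aZ^2$, and therefore
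\[
\nu_j(\pi_{j+1}^{1+a})\leq\pi_j^{1+a}e^{a\delta_j^2/v_j}\leq\pi_j^{1+a(1-C\cE_j)}.
\]
Starting with $a=1$ at $j=m$ and iterating backwards, we obtain $\|\mu(E\mid\sigma_Y)\|_2^2\leq\mu(E)^{1+\kappa}$. Apply this to the events $\{|f|>\max(t,N)\}$, which have probability at most $\max(t,N)^{-2}$, and integrate over $t>0$.
\end{proof}

To make $\cE$ small, we compare dilution with an increase of the temperature. Such comparisons are classical, see Aizenman, Chayes, Chayes and Newman \cite{ACCN}.

\begin{Lem}\label{lem:dilute}
Let $x\neq y$ and $w\leq|x-y|/2$. If $\Pi$ is a $p$-percolation with $p\geq q$ on $\Lambda_w(x)\setminus\{x\}$, then
\[
\E G^{\Pi\setminus\{x,y\}}(x,y)\leq Ce^{-cw\sqrt q}|x-y|^{2-d}.
\]
\end{Lem}

\begin{proof}
Let $\zeta_{z,i}$, for $z\in\Lambda_w(x)$ and $1\leq i\leq d$, be independent Bernoulli variables with parameter $q/d$. Remove the edge $\{z,z+e_i\}$ if $\zeta_{z,i}=1$, and let $\tilde G$ be the resulting two-point function. We can couple so that $z\in\Pi$ whenever $z\neq x$ and some $\zeta_{z,i}$ equals one. With probability at least $c$, all $\zeta_{x,i}$ vanish. Hence $\E G^{\Pi\setminus\{x,y\}}(x,y)\leq C\E\tilde G(x,y)$ by Griffiths' inequality.

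As a function of $t=\tanh J_e$ for a single edge $e$, a two-point function has the form $(a+a't)/(1+a''t)$ with $a''\geq0$. It is increasing, and so it is concave. Jensen's inequality, applied edge by edge, gives $\E\tilde G\leq G_J$, where $J\leq\beta_c$ everywhere and $J\leq\beta_c-cq$ on all edges in $\Lambda_w(x)$.

By (C) and the inequality of Simon and Lieb \cite{Sim,Lie}, there is $\ell\leq Cq^{-1/2}$ such that $G_J(z,y)\leq\frac12\max_{z'\in\Lambda_\ell(z)}G_J(z',y)$ whenever $\Lambda_\ell(z)\subset\Lambda_w(x)$. Iterate this $\lfloor w/\ell\rfloor$ times and use (B).
\end{proof}

We now construct the lists. Let $A\subset\Z^d$ be finite, let $A^w$ be the set of sites within distance $w>0$ of $A$, and let $D\supset A^w$ be finite. Let $q\in(0,1]$ satisfy $q=1$ or $w\sqrt q\geq1$. Attach independent labels $\xi_z$, uniform on $[0,1]$, to the sites of $D$.
\begin{itemize}
\item In stage $0$, list the sites $z\in D$ with $\xi_z\leq q$.
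\item In stage $k\geq1$, list the remaining sites $z\in A^{w2^{-k}}$ with $\xi_z\leq q_k:=\min(1,16^kq)$.
\end{itemize}
Within each stage the sites are ordered by increasing labels. We stop after the first stage with $q_k=1$, so the list contains $A$. We call it the \emph{$(A,D,w,q)$-list}, and $P(x)$ denotes the set of sites listed before $x$.

\begin{Lem}\label{lem:order}
If $x\in D$ and $\dist(y,D)\geq w$, then
\[
\E\big[1_{\{x\text{ is listed}\}}G^{P(x)}(x,y)\big]\leq Cq|x-y|^{2-d}.
\]
The contribution of the stages $k\geq1$ satisfies this bound with an additional factor $e^{-cw\sqrt q}$. Consequently, for independent $(A,D,w,q)$- and $(A',D',w',q')$-lists with $\dist(D,D')\geq\max(w,w')$,
\begin{equation}\label{eq:energy}
\E\cE\leq Cqq'|D||D'|\dist(D,D')^{4-2d}.
\end{equation}
If $w=w'$ and $q=q'$, the terms $g_{ij}^2$ for which $x_i$ or $y_j$ is not listed in stage $0$ satisfy \eqref{eq:energy} with an additional factor $e^{-cw\sqrt q}$.
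\end{Lem}

\begin{proof}
Stage $0$ is covered by (B). If $x$ is listed in stage $k\geq1$, then $\xi_x\leq q_k$. Moreover, $P(x)$ contains all $z\in\Lambda_{w2^{-k}}(x)\setminus\{x\}$ with $\xi_z\leq16^{k-1}q$, and this set is independent of $\xi_x$. By Lemma \ref{lem:dilute}, stage $k$ contributes at most $C16^kq\exp(-c2^kw\sqrt q)|x-y|^{2-d}$. Sum over $k$. For two lists, use $g_{ij}^2\leq G^{P(x_i)}(x_i,y_j)\,G^{P'(y_j)}(y_j,x_i)$ and independence.
\end{proof}

These lemmas suffice for Theorem \ref{thm:order}. For Theorem \ref{thm:limit} we need to know that a sparse set of spins says very little about a single edge. For a zero-field Ising measure $\nu$ with couplings in $[0,\beta_c]$ and an edge $e=\{u,v\}$, put
\[
s_e^\nu(P):=\nu\big(|\nu(\sigma_u\sigma_v\mid\sigma_P)-\nu(\sigma_u\sigma_v)|\big).
\]
This quantity is nondecreasing in $P$.

\begin{Lem}\label{lem:edge}
If $\Pi$ is a $p$-percolation with $p\leq q\leq1$, then for every site $y$
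\[
\E s^\nu_e(\Pi\cup\{y\})\leq Cq^{21/20}+Cq^{1/8}G(u,y)^{3/4}.
\]
\end{Lem}

\begin{proof}
Write $s=s_e^\nu$, $m_z=\nu(\sigma_z\mid\sigma_P)$ and $H_z(P)=\sum_{z'\in P}G(z,z')^2$. By (A), the centered variable $\nu(\sigma_u\sigma_v\mid\sigma_P)-\nu(\sigma_u\sigma_v)$ is at most $m_um_v$. So by Lemma \ref{lem:mart} and (B),
\begin{equation}\label{eq:s1}
s(P)\leq2\nu(|m_um_v|)\leq CH_u(P).
\end{equation}

Revealing one more spin $\sigma_z$ changes the conditional mean of $\sigma_u\sigma_v$ by the amount $\Gamma(\sigma_z-m_z)/(1-m_z^2)$, where $\Gamma=\Cov_\nu(\sigma_u\sigma_v,\sigma_z\mid\sigma_P)$. The conditional mean of the absolute value of this change is $|\Gamma|$. Lemma \ref{lem:mart} gives $|\Gamma|\leq CG(u,z)$. We also have $|\Gamma|\leq|\nu(\sigma_u\sigma_v\sigma_z\mid\sigma_P)|+|m_z|$. Both conditional means are centered by spin-flip symmetry, so Lemma \ref{lem:mart} bounds their second moments. Hence
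\begin{equation}\label{eq:s2}
s(P\cup\{z\})\leq s(P)+C\min\big\{G(u,z),\,(H_u(P)+H_z(P))^{1/2}\big\}.
\end{equation}

Put $\lambda=q^{-1/(4d)}$ and $\Pi'=\Pi\setminus\Lambda_\lambda(u)$. Since $d>4$, we have $\E H_z(\Pi)\leq Cq$ and $\E H_u(\Pi')\leq Cq\lambda^{4-d}$. The number of points of $\Pi$ in $\Lambda_\lambda(u)$ is independent of $\Pi'$. If it is zero, use \eqref{eq:s1}. If it is one, use \eqref{eq:s1} and \eqref{eq:s2} with $P=\Pi'$. Otherwise use $s\leq2$. This gives
\[
\E s(\Pi)\leq C\big(q\lambda^{4-d}+q^{3/2}\lambda^d+q^2\lambda^{2d}\big)\leq Cq^{21/20}.
\]
By \eqref{eq:s2}, adding $y$ costs at most $C\min\{G(u,y),\sqrt q\}\leq Cq^{1/8}G(u,y)^{3/4}$.
\end{proof}

The next lemma is an approximate Gaussian integration by parts formula. It rests on the backbone expansion (see \cite{Aiz,AF}), in the spirit of the random walk representation of Brydges, Fr\"ohlich and Spencer \cite{BFS}.

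\begin{Lem}\label{lem:ibp}
Let $\Pi$ be a $p$-percolation with $p\leq q\leq 1$. There are variables $\tau_{xy}\geq0$, depending only on $\Pi\setminus\{x,y\}$, with
\[
\E\tau_{xy}\leq C\big(q^{21/20}\langle x-y\rangle^2+q^{1/8}\big)G(x,y),
\]
such that for every value of $\Pi$ and every function $\Phi$ of $\sigma_\Pi$ with $\max_x|\partial_x\Phi|\leq b$,
\[
\Big|\mu(\sigma_y\Phi)-\sum_{x\in\Pi}G(x,y)\mu(\partial_x\Phi)\Big|\leq b\sum_{x\in\Pi}\tau_{xy}.
\]
\end{Lem}

\begin{proof}
We argue in a finite box with an ordered edge set $E$. Put $t=\tanh\beta_c$ and $Z_A(E)=\sum_Ht^{|H|}$, where the sum is over all $H\subset E$ whose set of odd-degree vertices is $A$. Then $\mu(\prod_{z\in A}\sigma_z)=Z_A(E)/Z_\emptyset(E)$.

Explore $H$ from $y$ as follows. At the current vertex, inspect the uninspected edges in order and move along the first one that belongs to $H$. Stop if there is none. This produces a trail $\gamma$ with an endpoint $x$. The trail determines the set $\bar\gamma$ of inspected edges, and $x$ is isolated in $E\setminus\bar\gamma$. Summing over $H\setminus\bar\gamma$ gives
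\[
Z_{A\triangle\{y\}}(E)=\sum_x\sum_{\gamma:y\to x}t^{|\gamma|}Z_{A\triangle\{x\}}(E\setminus\bar\gamma).
\]
Let $\mu^\gamma$ be the model on $E\setminus\bar\gamma$ and put $W(\gamma)=t^{|\gamma|}Z_\emptyset(E\setminus\bar\gamma)/Z_\emptyset(E)$. By linearity, and since $x$ is isolated, every function $\Phi$ satisfies
\begin{equation}\label{eq:backbone}
\mu(\sigma_y\Phi)=\sum_x\sum_{\gamma:y\to x}W(\gamma)\,\mu^\gamma(\partial_x\Phi).
\end{equation}
The choice $\Phi=\sigma_x$ shows that $\sum_{\gamma:y\to x}W(\gamma)=G(x,y)$.

Now cut $\gamma$ at its first visit to a vertex $u$. The weight factorizes, and the continuation is the same exploration started at $u$ in a subgraph. So the continuations ending at $x$ have total weight at most $G(u,x)$, and those ending at $u$ have total weight one. The latter fact shows that the initial pieces have total weight $G(y,u)$. Hence
\begin{equation}\label{eq:visit}
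\sum_{\gamma:y\to x,\ u\in\gamma}W(\gamma)\leq G(y,u)G(u,x).
\end{equation}

For $0\leq\lambda\leq1$, let $\nu_{\gamma,\lambda}$ be the model with coupling $\lambda\beta_c$ on $\bar\gamma$ and $\beta_c$ elsewhere. The function $\partial_x\Phi$ vanishes for $x\notin\Pi$ and depends only on the spins in $P=(\Pi\cup\{y\})\setminus\{x\}$. Differentiating $\nu_{\gamma,\lambda}(\partial_x\Phi)$ in $\lambda$, we see from \eqref{eq:backbone} that the asserted inequality holds with
\[
\tau_{xy}=\beta_c\sum_{\gamma:y\to x}W(\gamma)\sum_{e\in\bar\gamma}\int_0^1s_e^{\nu_{\gamma,\lambda}}(P)\,d\lambda.
\]
Every edge of $\bar\gamma$ has an endpoint on $\gamma$. By Lemma \ref{lem:edge} and \eqref{eq:visit},
\[
\E\tau_{xy}\leq C\sum_uG(y,u)G(u,x)\big(q^{21/20}+q^{1/8}G(u,y)^{3/4}\big).
\]
By (B), $\sum_uG(y,u)G(u,x)\leq C\langle x-y\rangle^{4-d}$. Since $\frac74(d-2)>d$, we also have $\sum_uG(y,u)^{7/4}G(u,x)\leq C\langle x-y\rangle^{2-d}$. These bounds are uniform in the box. As $\Pi$ takes finitely many values, we can pass to infinite volume along a subsequence.
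\end{proof}

By (B) and the Arzel\`a--Ascoli theorem, every sequence $L\to\infty$ has a subsequence along which
\begin{equation}\label{eq:K}
L^{d-2}G(0,\lfloor Lx\rfloor)\to K(x)\quad\text{locally uniformly on }\R^d\setminus\{0\}.
\end{equation}
We fix such a subsequence, and we write $K$ also for the convolution operator. For a bounded function $\sfp\geq0$ with compact support, put
\[
\cC_\sfp:=K-K\sqrt{\sfp}\,\big(1+\sqrt{\sfp}K\sqrt{\sfp}\big)^{-1}\sqrt{\sfp}K .
\]
This is the conditional covariance of a Gaussian field with covariance $K$, given the sum of $\sqrt{\sfp}$ times the field and an independent white noise.

\begin{Lem}\label{lem:linear}
Let $f$ and $\sfp\geq0$ be bounded, compactly supported and almost everywhere continuous. Let $\Pi$ be a $p$-percolation with $p(x)=L^{-2}\sfp(x/L)$. Then
\[
\E\Var\big(\phi_L(f)\mid\sigma_\Pi\big)\to\langle f,\cC_\sfp f\rangle .
\]
\end{Lem}

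\begin{proof}
Here constants may depend on $f$ and $\sfp$. Put $f_L(x)=L^{-(d+2)/2}f(x/L)$ and $b=L^{1-d/2}$. Then $G|f_L|\leq Cb$, $Gp\leq C$ and $b^2\sum_xp(x)\leq C$. Define
\[
u=Gf_L-G\sqrt p\,(1+\sqrt p\,G\sqrt p)^{-1}\sqrt p\,Gf_L,\qquad\text{so that}\qquad u=G(f_L-pu).
\]
As $G$ is positive semidefinite, $\|\sqrt p\,u\|_2\leq\|\sqrt p\,Gf_L\|_2\leq C$. Splitting the sum $G(pu)$ at distance $\varepsilon L$ and using the Cauchy--Schwarz inequality for the distant part gives $\|u\|_\infty\leq Cb+C\varepsilon^2\|u\|_\infty+C\varepsilon^{2-d}b$. With a small fixed $\varepsilon$ we get $\|u\|_\infty\leq Cb$.

Put $a=f_L-1_\Pi u$, $F=\sum_ya(y)\sigma_y$ and $\Phi=\mu(F\mid\sigma_\Pi)$. Since $F$ differs from $\phi_L(f)$ by a function of $\sigma_\Pi$,
\[
\E\Var(\phi_L(f)\mid\sigma_\Pi)=\E F^2-\E\Phi^2 .
\]
The first term is
\[
\E\langle a,Ga\rangle=\langle f_L-pu,u\rangle+\sum_xp(x)(1-p(x))u(x)^2=\langle f_L,u\rangle+O(L^{-2}).
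\]
By (B) and \eqref{eq:K}, the operators with kernels $L^{d-2}G(\lfloor Lx\rfloor,\lfloor Ly\rfloor)$ converge to $K$ in norm on $L^2$ of any ball. The inverses in the definition of $u$ are contractions, and hence $\langle f_L,u\rangle\to\langle f,\cC_\sfp f\rangle$.

It remains to show that $\E\Phi^2=\E\sum_ya(y)\mu(\sigma_y\Phi)$ tends to zero. By (A), we have $|\partial_x\Phi|\leq(G|f_L|)(x)+|u(x)|\leq Cb$. Lemma \ref{lem:ibp} thus gives
\[
\E\Phi^2\leq Cb\,\E\sum_{x\in\Pi}|(Ga)(x)|+Cb\,\E\sum_{x\in\Pi}\sum_y|a(y)|\tau_{xy}.
\]
For $x\in\Pi$, the equation for $u$ and $G(x,x)=1$ give
\[
(Ga)(x)=p(x)u(x)+\sum_{y\neq x}\big(p(y)-1_\Pi(y)\big)G(x,y)u(y).
\]
The right-hand side is independent of $1_\Pi(x)$. Its $L^2$ norm is at most $Cb/L$, because $G(x,\cdot)$ is square summable. So the first term is $O(1/L)$. In the second term $|x-y|\leq CL$, so that $\E\tau_{xy}\leq CL^{-1/10}G(x,y)$. By independence, this term is at most
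\[
CbL^{-1/10}\sum_xp(x)\Big(b+\sum_yG(x,y)\big(|f_L(y)|+bp(y)\big)\Big)\leq CL^{-1/10}.\qedhere
\]
\end{proof}

Lemma \ref{lem:linear} concerns averages of spins. The last lemma allows us to pass from single spins to such averages. A \emph{block} of side $\varepsilon L$ is a set $\mathsf Q_L$, where $\mathsf Q\subset\R^d$ is a half-open dyadic cube of side $\varepsilon$.

\begin{Lem}\label{lem:smooth}
Let $T,\delta,\eta>0$. There is a dyadic $\theta\in(0,1)$ such that the following holds for all small dyadic $\varepsilon$ and all large $L$. Let $\Pi$ be a $p$-percolation with $p\leq T/L^2$, let $Q$ be a block of side $\varepsilon L$, and let $\dist(x,Q)\geq\delta L$. Put $h(y)=\Cov(\sigma_x,\sigma_y\mid\sigma_\Pi)$ for $y\in Q$, and let $\sfP$ be the averaging over the blocks of side $\theta\varepsilon L$ in $Q$. Then
\[
\E\|h-\sfP h\|_2^2\leq\eta|Q|L^{4-2d}.
\]
\end{Lem}

\begin{proof}
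Put $\ell=\varepsilon L$ and $h'=h-\sfP h$. Let $\nu$ be the conditional law given $\sigma_\Pi$, and let $\Gamma_Q$ and $G_Q$ be the covariance matrices of $\sigma_Q$ under $\nu$ and $\mu$. We have $\|h'\|_2^2=\Cov_\nu(\sigma_x,\sum_yh'(y)\sigma_y)$ and $\sfP h'=0$. The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{eq:rough}
\|h'\|_2^2\leq\Var_\nu\big(\nu(\sigma_x\mid\sigma_Q)\big)\,\big(\|(1-\sfP)G_Q\|+\|G_Q-\Gamma_Q\|\big).
\end{equation}
Apply Lemma \ref{lem:mart} to an independent $(Q,Q^\ell,\ell,\ell^{-2})$-list and average over the list. By Lemma \ref{lem:order}, the first factor is at most $C\ell^{d-2}(\delta L)^{4-2d}$, for every value of $\Pi$ and $\sigma_\Pi$.

The gradient bound in (B) and Schur's test give $\|(1-\sfP)G_Q\|\leq C\theta\ell^2$. By (A), the entries of $G_Q-\Gamma_Q$ lie between $0$ and those of $G_Q$. So the entries with $|y-y'|\leq\theta\ell$ form a matrix of norm at most $C\theta^2\ell^2$. By Lemma \ref{lem:mart}, the expected sum of all entries is
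\[
\E\big[\mu(M_Q\mid\sigma_\Pi)^2\big]\leq TL^{-2}\sum_z\Big(\sum_{y\in Q}G(z,y)\Big)^2\leq CT\varepsilon^2\ell^{d+2}.
\]
Each entry with $|y-y'|>\theta\ell$ is at most $C(\theta\ell)^{2-d}$. The expected sum of the squares of these entries is thus at most $CT\varepsilon^2\theta^{2-d}\ell^4$. Altogether, the second factor in \eqref{eq:rough} has expectation at most $C\ell^2(\theta+\varepsilon\sqrt{T\theta^{2-d}})$. Choose first $\theta$ and then $\varepsilon$ small.
\end{proof}

\subsection{Proof of the Main Results}

\begin{proof}[Proof of Theorem \ref{thm:order}]
By the Markov property, we may replace $\Lambda_R^c$ by $A'=\Lambda_{R+1}\setminus\Lambda_R$ in the upper bounds. Take independent lists for $A=\Lambda_r$ and $A'$ with
\[
w=r/4,\quad w'=R/8,\quad D=A^w,\quad D'=(A')^{w'},
\]
and with $q=\min(1,w^{-2})$, $q'=\min(1,w'^{-2})$. Then $q|D|\leq Cr^{d-2}$, $q'|D'|\leq CR^{d-2}$ and $\dist(D,D')\geq R/4$. By \eqref{eq:energy}, some realization of the lists has $\cE\leq C(r/R)^{d-2}$. Lemma \ref{lem:lists}(a) gives both upper bounds.

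Now put $M=M_{\Lambda_r}$ and $M'=M_{\Lambda_{2R}\setminus\Lambda_R}$. By (B), $\Cov(M,M')\geq cr^dR^2$, $\Var M\leq Cr^{d+2}$ and $\Var M'\leq CR^{d+2}$. Hence $\corr(M,M')^2\geq c(r/R)^{d-2}$, which is the lower bound for $\rho$. By (A), an external field does not increase the variance of $M$, so that $\mu(e^{\lambda M})\leq e^{\lambda^2\Var(M)/2}$. The variational formula for relative entropy then yields
\[
I(\Lambda_r,\Lambda_R^c)\geq\frac{\Var\big(\mu(M\mid\sigma_{\Lambda_R^c})\big)}{2\Var M}\geq\frac12\corr(M,M')^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
It is enough to prove the statements along an arbitrary subsequence satisfying \eqref{eq:K}. By Lemma \ref{lem:K} in Appendix \ref{app}, $K$ is a positive multiple of $|x|^{2-d}$. We normalize $\phi$ to have covariance $K$.

\emph{Step 1: lower bounds.} By (D) and \eqref{eq:K}, finite families of the statistics $\phi_L(f)$, $f\in C_c^\infty(\R^d)$, converge to those of $\phi$, in law and with their covariances. The theorem of Kolmogorov and Rozanov \cite{KR} for $\phi$ gives the last statement of Theorem \ref{thm:limit}. Together with the lower semicontinuity of mutual information, we obtain
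\begin{equation}\label{eq:lower}
\liminf_LI(U_L,V_L)\geq I_\phi(U,V),\qquad\liminf_L\rho(U_L,V_L)\geq\rho_\phi(U,V).
\end{equation}

\emph{Step 2: reduction to sparse sets.} Fix $\delta\leq\dist(U,V)/5$ and $T\geq\delta^{-2}$. From now on, constants may depend on $U$, $V$ and $\delta$. Choose a finite union $\tilde U$ of half-open dyadic cubes which contains $\overline{U^\delta}$ and has its closure in $U^{2\delta}$. Choose $\tilde V$ in the same way. Take independent lists for $U_L$ and $V_L$ with
\[
D=\tilde U_L,\qquad D'=\tilde V_L,\qquad w=w'=\delta L,\qquad q=q'=T/L^2 .
\]
By \eqref{eq:energy} and Lemma \ref{lem:lists}(a),
\begin{equation}\label{eq:finite}
I(U_L,V_L)\leq C\E\cE\leq CT^2 .
\end{equation}
In particular, $I_\phi(U,V)$ is finite.

For $s,t\in[0,T]$, let $\Pi_{s,t}$ consist of the sites of $D$ with label less than $s/L^2$ and the sites of $D'$ with label less than $t/L^2$. We average \eqref{eq:chain} over the lists. The terms that involve a stage $k\geq1$ are bounded by Lemma \ref{lem:order}. In the other terms we integrate over the labels of $x_i$ and $y_j$. This gives
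\[
I(U_L,V_L)\leq\frac1{L^4}\int_0^T\!\!\int_0^T\sum_{x\in D,\,y\in D'}I\big(\sigma_x;\sigma_y\mid\sigma_{\Pi_{s,t}\setminus\{x,y\}}\big)\,ds\,dt+CT^2e^{-c\sqrt T}.
\]
We now apply \eqref{eq:binary}. The conditional covariances are at most $CL^{2-d}$ by (A). The conditional means of $\sigma_x$ and $\sigma_y$ have second moments at most $CT/L^2$ by Lemma \ref{lem:mart}. Also, $x$ or $y$ belongs to $\Pi_{s,t}$ with probability at most $2T/L^2$. With $\Gamma_{s,t}(x,y):=\Cov(\sigma_x,\sigma_y\mid\sigma_{\Pi_{s,t}})$, it follows that
\begin{equation}\label{eq:sparse}
I(U_L,V_L)\leq\frac1{2L^4}\int_0^T\!\!\int_0^T\sum_{x\in D,\,y\in D'}\E\Gamma_{s,t}(x,y)^2\,ds\,dt+CT^2e^{-c\sqrt T}+o(1).
\end{equation}

\emph{Step 3: comparison with the Gaussian field.} Fix $\eta>0$ and take $\theta,\varepsilon$ from Lemma \ref{lem:smooth}, with $\varepsilon$ so small that $\tilde V$ is a union of dyadic cubes of side $\varepsilon$. Let $f_1,\dots,f_n$ be the $L^2$-normalized indicators of the dyadic cubes of side $\theta\varepsilon$ in $\tilde V$. Decomposing $\Gamma_{s,t}(x,\cdot)$ into its block averages and the orthogonal remainder, we get for $x\in D$
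\[
\sum_{y\in D'}\E\Gamma_{s,t}(x,y)^2\leq(1+o(1))L^2\sum_{k=1}^n\E\Cov\big(\sigma_x,\phi_L(f_k)\mid\sigma_{\Pi_{s,t}}\big)^2+\eta|D'|L^{4-2d}.
\]
Reveal the sites of $D$ in the order of their labels. Revealing $\sigma_x$ lowers the expected conditional variance of a statistic $F$ by the expectation of its squared conditional covariance with $\sigma_x$, divided by the conditional variance of $\sigma_x$. The latter is at most one. Thus
\[
\frac1{L^2}\int_0^T\sum_{x\in D}\E\Cov(\sigma_x,F\mid\sigma_{\Pi_{s,t}})^2ds\leq\E\Var(F\mid\sigma_{\Pi_{0,t}})-\E\Var(F\mid\sigma_{\Pi_{T,t}}).
\]
Write $\cC_{s,t}=\cC_\sfp$ for $\sfp=s1_{\tilde U}+t1_{\tilde V}$. By \eqref{eq:sparse}, Lemma \ref{lem:linear} and dominated convergence,
\begin{equation}\label{eq:almost}
\limsup_LI(U_L,V_L)\leq\frac12\int_0^T\sum_{k=1}^n\big\langle f_k,(\cC_{0,t}-\cC_{T,t})f_k\big\rangle\,dt+C\eta T^2+CT^2e^{-c\sqrt T}.
\end{equation}

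We claim that the first term on the right is at most $I_\phi(U^{2\delta},V^{2\delta})$. This is a form of the relation between information and estimation error, see Guo, Shamai and Verd\'u \cite{GSV}. Let $\Xi$ and $\Xi'$ be the vectors of values of $\phi$ at the normalized indicators of all dyadic cubes of side $2^{-m}\leq\theta\varepsilon$ in $\tilde U$ and in $\tilde V$. Put $Y=\sqrt T\,\Xi+N$ and $Z_t=\sqrt t\,\Xi'+N'$, with independent standard Gaussian vectors $N,N'$. Then
\begin{align*}
I_\phi(U^{2\delta},V^{2\delta})\geq I(Y;Z_T)&=\frac12\log\frac{\det(1+T\Cov(\Xi'))}{\det(1+T\Cov(\Xi'\mid Y))}\\
&=\frac12\int_0^T\Tr\big(\Cov(\Xi'\mid Z_t)-\Cov(\Xi'\mid Z_t,Y)\big)\,dt .
\end{align*}
The matrix in the trace is positive semidefinite. So its trace is at least the sum of its quadratic forms at the orthonormal vectors $f_1,\dots,f_n$. As $m\to\infty$, these converge to $\langle f_k,(\cC_{0,t}-\cC_{T,t})f_k\rangle$, and the claim follows.

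In \eqref{eq:almost} we now let $\eta\to0$, then $T\to\infty$, and then $\delta\to0$. By Assumption \ref{ass:reg} and \eqref{eq:lower}, $I(U_L,V_L)\to I_\phi(U,V)$.

\emph{Step 4: the maximal correlation.} Fix $\eta>0$. Choose finitely many linearly independent test functions in $C_c^\infty(U)$, partition the range of the resulting Gaussian vector into finitely many rectangles, and let $S$ be the index of the rectangle containing this vector. Define $S'$ in the same way for $V$. The choices can be made so that $I(S;S')\geq I_\phi(U,V)-\eta$. Let $S_L,S'_L$ be the corresponding variables for $\phi_L$. They have finitely many values and converge jointly in law. Hence
\[
I(S_L;S'_L)\to I(S;S'),\qquad\rho(S_L,S'_L)\to\rho(S,S')\leq\rho_\phi(U,V).
\]
Define a law $\tilde\mu$ for $(\sigma_{U_L},\sigma_{V_L})$ by first sampling $(S_L,S'_L)$ from $\mu$, and then sampling $\sigma_{U_L}$ given $S_L$ and $\sigma_{V_L}$ given $S_L'$ independently. This law has the same marginals as $\mu$, and its maximal correlation is $\rho(S_L,S'_L)$. The relative entropy of $\mu$ with respect to $\tilde\mu$ equals $I(U_L,V_L)-I(S_L;S'_L)$. By Step 3 it is at most $2\eta$ for large $L$. By Pinsker's inequality, the total variation distance is then at most $\sqrt\eta$.

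Let $f(\sigma_{U_L})$ and $g(\sigma_{V_L})$ be centered with variance one. For a fixed $T$, some realization of the lists of Step 2 has $\cE\leq C$, and always $\cE_j\leq CL^{4-d}$. So Lemma \ref{lem:lists}(b) applies for large $L$, also with the two lists exchanged, and $\kappa>0$ does not depend on $L$. It shows that replacing $f$ and $g$ by $f1_{\{|f|\leq N\}}$ and $g1_{\{|g|\leq N\}}$ changes their covariance by at most $CN^{-\kappa}$. For the truncated functions we compare $\mu$ with $\tilde\mu$ and obtain
\[
\limsup_L\rho(U_L,V_L)\leq\rho_\phi(U,V)+2N^2\sqrt\eta+CN^{-\kappa}.
\]
Let $\eta\to0$ and then $N\to\infty$. Together with \eqref{eq:lower}, this completes the proof.
\end{proof}

\appendix

\section{The Limiting Covariance}\label{app}

For sufficiently large $d$, the following lemma is a consequence of the lace expansion of Sakai \cite{Sak}. We give a short proof for all $d\geq5$, which uses only (A), (B) and Lemmas \ref{lem:dilute} and \ref{lem:linear}.

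\begin{Lem}\label{lem:K}
Every limit $K$ in \eqref{eq:K} is a positive multiple of $|x|^{2-d}$.
\end{Lem}

\begin{proof}
The kernel $K$ is positive definite and invariant under the symmetries of the cube, and $c|x|^{2-d}\leq K(x)\leq C|x|^{2-d}$. Since $d>4$, we have $K\in L^1+L^2$. So its Fourier transform is a function $\hat K\geq0$.

Fix $t>0$, and let $\sfp$ be $t$ times the indicator of the ball of radius $m$. Let $f,g\geq0$ be test functions supported in the ball of radius $m/2$. By Lemma \ref{lem:linear} and polarization, $\langle f,\cC_\sfp g\rangle$ is the limit of $\E\Cov(\phi_L(f),\phi_L(g)\mid\sigma_\Pi)$. So (A) and Lemma \ref{lem:dilute} give
\begin{equation}\label{eq:screen}
0\leq\langle f,\cC_\sfp g\rangle\leq C\iint f(x)g(y)e^{-c\sqrt t|x-y|}|x-y|^{2-d}\,dx\,dy,
\end{equation}
with constants independent of $t$ and $m$. The form $\langle f,\cC_\sfp f\rangle$ is the minimum of $\langle f-a,K(f-a)\rangle+\|a\|_2^2/t$ over all $a$ supported in the ball of radius $m$. Minimizing in Fourier space shows that, as $m\to\infty$, $\cC_\sfp$ converges on test functions to the convolution with a kernel $A_t$, where $\hat A_t=\hat K/(1+t\hat K)$. By \eqref{eq:screen},
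\[
0\leq A_t(x)\leq Ce^{-c\sqrt t|x|}|x|^{2-d}.
\]
Hence $t^2\int|x|^2A_t\leq C$ and $t^2\int|x|^4A_t\leq C/t$. A Taylor expansion and cubic symmetry give, for almost every $k$,
\[
\frac t{1+t\hat K(k)}=t-t^2\hat A_t(k)=m_t+a_t|k|^2+O(|k|^4/t),
\]
where $m_t\geq0$ and $0\leq a_t\leq C$. Let $t\to\infty$ along a subsequence. As $\hat K$ is not identically zero, $m_t$ stays bounded, and we obtain $1/\hat K(k)=m_\infty+a_\infty|k|^2$. If $m_\infty$ were positive, $K$ would be integrable, contrary to its lower bound. So $\hat K(k)=1/(a_\infty|k|^2)$, which proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aiz} M. Aizenman, \emph{Geometric analysis of $\varphi^4$ fields and Ising models. Parts I and II}, Comm. Math. Phys. \textbf{86} (1982), 1--48.

\bibitem{ACCN} M. Aizenman, J. T. Chayes, L. Chayes and C. M. Newman, \emph{The phase boundary in dilute and random Ising and Potts ferromagnets}, J. Phys. A \textbf{20} (1987), L313--L318.

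\bibitem{ADC} M. Aizenman and H. Duminil-Copin, \emph{Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models}, Ann. of Math. \textbf{194} (2021), 163--235.

\bibitem{AF} M. Aizenman and R. Fern\'andez, \emph{On the critical behavior of the magnetization in high-dimensional Ising models}, J. Stat. Phys. \textbf{44} (1986), 393--454.

\bibitem{BD} R. Bauerschmidt and B. Dagallier, \emph{Log-Sobolev inequality for near critical Ising models}, Comm. Pure Appl. Math. \textbf{77} (2024), 2568--2576.

\bibitem{Bra} R. C. Bradley, \emph{Basic properties of strong mixing conditions. A survey and some open questions}, Probab. Surv. \textbf{2} (2005), 107--144.

\bibitem{BFS} D. Brydges, J. Fr\"ohlich and T. Spencer, \emph{The random walk representation of classical spin systems and correlation inequalities}, Comm. Math. Phys. \textbf{83} (1982), 123--150.

\bibitem{CH} H. Casini and M. Huerta, \emph{Remarks on the entanglement entropy for disconnected regions}, J. High Energy Phys. 2009, no.~3, 048.

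\bibitem{CE} Y. Chen and R. Eldan, \emph{Localization schemes: a framework for proving mixing bounds for Markov chains}, arXiv:2203.04163.

\bibitem{DSS} J. Ding, J. Song and R. Sun, \emph{A new correlation inequality for Ising models with external fields}, Probab. Theory Related Fields \textbf{186} (2023), 477--492.

\bibitem{DHN} H. Duminil-Copin, C. Hongler and P. Nolin, \emph{Connection probabilities and RSW-type bounds for the two-dimensional FK Ising model}, Comm. Pure Appl. Math. \textbf{64} (2011), 1165--1198.

\bibitem{DP} H. Duminil-Copin and R. Panis, \emph{New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions}, Comm. Math. Phys. \textbf{406} (2025).

\bibitem{ES} R. G. Edwards and A. D. Sokal, \emph{Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm}, Phys. Rev. D \textbf{38} (1988), 2009--2012.

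\bibitem{EGPS} D. van Engelenburg, C. Garban, R. Panis and F. Severo, \emph{One-arm exponents of the high-dimensional Ising model}, arXiv:2510.23423.

\bibitem{Fro} J. Fr\"ohlich, \emph{On the triviality of $\lambda\varphi^4_d$ theories and the approach to the critical point in $d\geq4$ dimensions}, Nuclear Phys. B \textbf{200} (1982), 281--296.

\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer, \emph{Infrared bounds, phase transitions and continuous symmetry breaking}, Comm. Math. Phys. \textbf{50} (1976), 79--95.

\bibitem{GY} I. M. Gelfand and A. M. Yaglom, \emph{Calculation of the amount of information about a random function contained in another such function}, Amer. Math. Soc. Transl. (2) \textbf{12} (1959), 199--246.

\bibitem{GSV} D. Guo, S. Shamai and S. Verd\'u, \emph{Mutual information and minimum mean-square error in Gaussian channels}, IEEE Trans. Inform. Theory \textbf{51} (2005), 1261--1282.

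\bibitem{KR} A. N. Kolmogorov and Yu. A. Rozanov, \emph{On strong mixing conditions for stationary Gaussian processes}, Theory Probab. Appl. \textbf{5} (1960), 204--208.

\bibitem{LMX} X. Li, W. Mei and A. Xia, \emph{Scaling relations for the three-dimensional Ising model}, arXiv:2612.27027.

\bibitem{Lie} E. H. Lieb, \emph{A refinement of Simon's correlation inequality}, Comm. Math. Phys. \textbf{77} (1980), 127--135.

\bibitem{McL} W. McLean, \emph{Strongly elliptic systems and boundary integral equations}, Cambridge University Press, 2000.

\bibitem{Nev} J. Neveu, \emph{Sur l'esp\'erance conditionnelle par rapport \`a un mouvement brownien}, Ann. Inst. H. Poincar\'e Sect. B \textbf{12} (1976), 105--109.

\bibitem{Pan} R. Panis, \emph{The incipient infinite cluster of the FK-Ising model in dimensions $d\geq3$ and the susceptibility of the high-dimensional Ising model}, arXiv:2406.15243.

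\bibitem{Pey} R. Peyre, \emph{Tensorizing maximal correlations}, arXiv:1004.1602.

\bibitem{Sak} A. Sakai, \emph{Lace expansion for the Ising model}, Comm. Math. Phys. \textbf{272} (2007), 283--344; corrected bounds in Comm. Math. Phys. \textbf{392} (2022), 783--823.

\bibitem{Sim} B. Simon, \emph{Correlation inequalities and the decay of correlations in ferromagnets}, Comm. Math. Phys. \textbf{77} (1980), 111--126.

\end{thebibliography}

\end{document}
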